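\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theor}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Sh}{\hat{\Sigma}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Components of the space of flat $Sp(2n,\R)$-connections]
{Connected components of the space of flat $Sp(2n,\R)$-connections
on a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R_d$ be the space of representations in $Sp(2n,\R)$, with Toledo
invariant $d$, of the fundamental group of a closed surface of genus
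$g\ge2$. We prove that $R_d$ is connected whenever $|d|<n(g-1)$. This
completes the count of connected components for all $n$. The proof carries
Kashaev's signed coordinates over to symplectic connections. On an
admissible triangulation, a flat connection of rank $2n$ amounts to nonzero
numbers on the edges together with a flat connection of rank $2n-2$ that has
one transvection in each triangle.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ with fundamental
group $\pi$. Put
\[
\kappa=2g-2,\qquad G=Sp(2n,\R),\qquad R=\Hom(\pi,G).
\]
A point of $R$ defines a flat symplectic vector bundle over $\Sigma$. Its
first Chern number $d$ is the \emph{Toledo invariant}, and the Milnor--Wood
inequality states that $|d|\le n(g-1)$. Let $R_d\subset R$ be the
corresponding level set. Since $G$ is connected, $R$ has the same components
as the moduli space of flat $G$-connections.

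The components were determined by Goldman \cite{Gold88} for $n=1$, and by
Gothen \cite{Got} and Garc\'ia-Prada and Mundet i Riera \cite{GM} for $n=2$.
For $n\ge3$, Garc\'ia-Prada, Gothen and Mundet i Riera \cite{GGM} used Higgs
bundles to show that $R_0$ is connected and that each of $R_{\pm n(g-1)}$
has $3\cdot2^{2g}$ components. They left the values $0<|d|<n(g-1)$ open.
Connectedness is the expected answer, but we know of no proof for any
$n\ge3$. Our main result settles this problem.

\begin{theor}\label{t:1}
Let $g\ge2$ and $n\ge1$. Then
\begin{description}
\item[(i)] for $|d|<n(g-1)$ the space $R_d$ is connected, and it contains
representations with values in $SL(2,\R)^n$;
\item[(ii)] for $n\ge3$ the space $R$ has exactly
$6\cdot2^{2g}+2n(g-1)-1$ connected components.
\end{description}
\end{theor}

Part (ii) follows from part (i) and the count of maximal components in
\cite{GGM}, which we do not reprove. Part (i) uses no Higgs bundles. It rests
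on the idea by which Kashaev \cite{Kas} extended Penner's coordinates
\cite{Pen} to all flat $PSL(2,\R)$-connections with parabolic punctures.
There, a triangulation whose edges join distinct fixed points gives a dense
chart with a sign in each triangle, and flips preserve the sum of the signs.
In higher rank we find that each triangle carries a transvection of the same
sign, acting on a space of smaller dimension. This leads to an induction on
$n$, for which we need the following spaces.

For a vector $u$ in a symplectic space and $\epsilon=\pm1$, put
\[
T_{\epsilon,u}(x)=x+\epsilon\pr{u}{x}u .
\]
An element of $G$ is \emph{loxodromic of type} $s\in\{\pm1\}^n$ if its
eigenvalues are real numbers $m_j^{\pm1}$ with $|m_1|>\dots>|m_n|>1$ and
$\sgn m_j=s_j$. Fix an oriented nonseparating simple closed curve $a$ with a
base point, and $k\ge0$ marked points $p_1,\dots,p_k$ away from $a$. For
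$\epsilon\in\{\pm1\}^k$ let $Y=Y_n(\epsilon,s)$ be the space of isomorphism
classes of the following data:
\begin{itemize}
\item a flat symplectic bundle $V$ of rank $2n$ over
$\Sigma\setminus\{p_1,\dots,p_k\}$ whose holonomy along $a$ is loxodromic of
type $s$;
\item eigenvectors $v^1,\dots,v^n$ of this holonomy for $m_1,\dots,m_n$;
\item a flat section $u_i$ near each $p_i$, possibly zero, such that the
counterclockwise holonomy around $p_i$ is $T_{\epsilon_i,u_i}$.
\end{itemize}
The space $Y_0$ is a point. The bundle of a point $y\in Y$ extends naturally
over $\Sigma$, with Chern number $d(y)$, and we put
\[
\sigma(y)=4d(y)+\sum_{i=1}^k\epsilon_i .
\]

Cut $\Sigma$ along $a$ and consider an arc $e$ with both ends on the cut.
Transport $v^1$ to the two ends and pair the resulting vectors along $e$.
This gives a number $\lambda_e$.

\begin{defin}
The arc $e$ is \emph{admissible} for $y\in Y$ if $\lambda_e\ne0$. A
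triangulation $\tau$ (see Section~\ref{s:tri}) is admissible for $y$ if all
its edges are. The set of such $y$ is denoted by $Y_\tau$.
\end{defin}

\begin{theor}\label{t:2}
Let $n\ge1$, $Y=Y_n(\epsilon,s)$, and let $\tau$ be a triangulation. Then
\begin{description}
\item[(i)] $Y_\tau$ is open and dense in $Y$;
\item[(ii)] there are a finite set $I$ and a decomposition
$Y_\tau=\coprod_{\xi\in\{\pm1\}^I}Y_{\tau,\xi}$ into open sets
\[
Y_{\tau,\xi}\cong\R_{>0}^I\times(1,\infty)\times
Y_{n-1}(\epsilon'(\xi),s'),\qquad s'=(s_2,\dots,s_n),
\]
where the last factor has one marked point in each of the $2\kappa+k$
triangles of $\tau$;
\item[(iii)] the projection to the last factor preserves $\sigma$;
\item[(iv)] if $|N|<2n\kappa+k$, then the set $Y^N=\sigma^{-1}(N)$ is
connected or empty.
\end{description}
\end{theor}

After $n$ applications of parts (ii) and (iii), the number $\sigma$ becomes
a sum of $2n\kappa+k$ signs. The inequality in part (iv) says that both signs
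occur, and this is the only way in which we use it.

For $n=1$, Kashaev's coordinates were used to count components by Yang
\cite{Yang}; see Ryu and Yang \cite{RY} for general punctured surfaces.
Other coordinates in higher rank are due to Fock and Goncharov \cite{FG}
and, using Lagrangians and Maslov indices, to Alessandrini, Guichard,
Rogozinnikov and Wienhard \cite{AGRW}. Counting real components by joining
orthants across walls is the method of Shapiro, Shapiro and Vainshtein
\cite{SSV} and of Zelevinsky \cite{Zel}.

Section~\ref{s:1} fixes conventions and treats the complexified spaces. The
first three parts of Theorem~\ref{t:2} are proved in Section~\ref{s:2}, and
the last one in Section~\ref{s:3}. In Section~\ref{s:4} we show that every
component of $R$ contains a representation that is loxodromic on $a$, and we
deduce Theorem~\ref{t:1}.

\section{Preliminaries}\label{s:1}

\subsection{The Chern number}
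The path $t\mapsto T_{\epsilon_i,tu_i}$, $0\le t\le1$, joins the identity to
the holonomy around $p_i$. Correcting parallel transport by this path gives
a trivialization of $V$ over a small circle around $p_i$, and hence an
extension of $V$ over $p_i$. The extension depends continuously on $y$, so
$d$ and $\sigma$ are locally constant on $Y$.

We shall compute $d$ as follows. Suppose that the complement of a subcomplex
of $\Sigma$ is a union of open discs, and that $\Lambda$ is a Lagrangian
subbundle over this subcomplex. Then $2d$ is the sum of the Maslov indices of
$\Lambda$ along the boundaries of the discs, each computed in a
trivialization over the disc.

\subsection{Triangulations}\label{s:tri}
Let $\Sh$ be the complement of a thin open annulus around $a$. A
\emph{triangulation} is a system of disjoint arcs in $\Sh$, called
\emph{edges}, which end on $\partial\Sh$, miss the marked points, and cut
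$\Sh$ into discs of two kinds. A \emph{triangle} has three edges as sides,
alternating with three \emph{short sides} in $\partial\Sh$, and contains no
marked point. A \emph{monogon} has one edge and one short side, and contains
exactly one marked point. By an Euler characteristic count there are
$2\kappa+k\ge4$ triangles. An edge is \emph{ordinary} if it does not bound a
monogon.

Write $v=v^1$ and $m=m_1$. Choose a segment across the annulus that misses
the base point and the ends of the edges. Then $v$ extends to a flat section
over the annulus cut along this segment, and it jumps by the factor $m$
across the cut. For each oriented edge $e$ this defines $\lambda_e$. For the
monogon around $p_i$, put $\mu_i=\pr{u_i}{v}$, where $v$ is taken at the
initial point of its edge.

Let $I$ be the disjoint union of the set of ordinary edges and the set of
marked points. Orient the ordinary edges. We call the corresponding numbers
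$\lambda_e$ and $\mu_i$ the \emph{coordinates} of $\tau$, and we write
$\xi\in\{\pm1\}^I$ for their signs.

When working in a face, or in a polygon made of several faces, we continue
$v$ along each short side from one of its ends. The pairings of the resulting
vectors agree with the $\lambda_e$ and $\mu_i$ up to fixed factors of the
form $\pm m^j$. Along the edge of the monogon around $p_i$, oriented
counterclockwise, the pairing is
\begin{equation}\label{eq:mono}
\pr{v}{T_{\epsilon_i,u_i}^{-1}v}=\epsilon_i\mu_i^2 .
\end{equation}
Thus $\tau$ is admissible exactly when all its coordinates are nonzero.

Let $v_1,v_2,v_3$ be the vectors on the short sides of a triangle $t$, in
counterclockwise order, and let $\lambda_{ij}=\pr{v_i}{v_j}$. The
\emph{sign} of $t$ is
\[
\epsilon'_t=\sgn(\lambda_{12}\lambda_{23}\lambda_{31}).
\]
It does not change when the $v_i$ are rescaled. For fixed $\epsilon$ and $s$
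it depends only on $\xi$, and by \eqref{eq:mono} it does not depend on the
signs of the $\mu_i$.

\subsection{Representation varieties}
Choose standard generators $a_j,b_j$ with $a_1=a$. Let
$H\subset G_\C^{2g}\times(\C^{2n})^k$ be defined by
\[
F:=\prod_{j=1}^g[A_j,B_j]\prod_{i=1}^kT_{\epsilon_i,u_i}=1,
\]
and let $H'\subset H$ be the subset where $A_1$ is diagonal with distinct
eigenvalues. The vectors $v^j$ extend uniquely to a symplectic eigenbasis.
In this basis $Y$ is an open semialgebraic subset of $H'(\R)$. For $k=0$ we
have $R=H(\R)$. Components of all these real sets are open and path
connected.

Let $\g$ be the Lie algebra of $G$. For a real point of $H$, let
$\z\subset\g$ consist of the elements that commute with all $A_j,B_j$ and
annihilate all $u_i$. The point is \emph{regular} if $\z=0$.

\begin{lemma}\label{l:irr}
The varieties $H$ and $H'$ are irreducible. Every neighborhood of a regular
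point in $H(\R)$, respectively $H'(\R)$, is Zariski dense in $H$,
respectively $H'$.
\end{lemma}

\begin{proof}
First we show that the image of $dF$ is the orthogonal complement of $\z$ for
the trace form. The derivatives in the $A_j,B_j$ span the complement of their
common centralizer \cite{Gold84}. Under the identification
$\g=\Sym^2\R^{2n}$, the derivative of $T_{\epsilon_i,u_i}$ has image
$u_i\cdot\R^{2n}$, whose complement is $\{X:Xu_i=0\}$. Such an $X$ commutes
with $T_{\epsilon_i,u_i}$, so the factors can be treated one after another.
Hence $H$ is smooth at regular points.

For irreducibility we count points, following Liebeck and Shalev
\cite{LS2}. Let $q$ be odd and $\Gamma=Sp(2n,\mathbb F_q)$. By Frobenius'
formula, the equation $\prod_j[A_j,B_j]=Z$ has
\[
|\Gamma|^{2g-1}\sum_\chi\chi(Z^{-1})\chi(1)^{1-2g}
\]
solutions in $\Gamma$, where $\chi$ runs over the irreducible characters. By
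\cite{LS1}, $\sum_{\chi\ne1}\chi(1)^{-2}\to0$ as $q\to\infty$. Therefore
$|H(\mathbb F_q)|=(1+o(1))q^D$, where $D=(2g-1)\dim G+2nk$. By the
Lang--Weil estimates, in each odd characteristic $H$ has dimension $D$ and
exactly one geometric component of this dimension. Every component has
dimension at least $D$, because $H$ is a fiber of $F$. So $H$ is irreducible
in all odd characteristics, and hence over $\C$.

The projection $A_1\colon H\to G_\C$ has a section: let $A_2$ be a fixed
regular semisimple element, let the remaining matrices be $1$, and let
$u_i=0$. For generic $A_1$ this is a smooth point of $H$. The generic fiber
is thus irreducible with a smooth rational point, so it is geometrically
irreducible. Since conjugation permutes the fibers, the fiber over a generic
diagonal matrix is irreducible. The conjugation map $G_\C\times H'\to H$ is
smooth, so every component of $H'$ dominates the diagonal torus. Hence $H'$
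is irreducible, and it is smooth at regular points.

The last assertion holds near any smooth real point of an irreducible
variety.
\end{proof}

\section{Proof of Theorem~\ref{t:2}(i)--(iii)}\label{s:2}

\subsection{Preparation}
Let $v_i,v_j$ be vectors in a symplectic space with $\lambda_{ij}\ne0$. The
space $W_{ij}=\{v_i,v_j\}^\perp$ projects isomorphically onto both
$v_i^\perp/\R v_i$ and $v_j^\perp/\R v_j$. This identifies the two quotients.

\begin{lemma}\label{l:tri}
Suppose that $\lambda_{12}\lambda_{23}\lambda_{31}\ne0$, and let $\epsilon'$
be the sign of this product. Write
\begin{equation}\label{eq:v2}
v_2=\frac{\lambda_{23}}{\lambda_{13}}v_1+
\frac{\lambda_{12}}{\lambda_{13}}v_3+w,\qquad
u=\left|\frac{\lambda_{31}}{\lambda_{12}\lambda_{23}}\right|^{1/2}w,
\end{equation}
so that $w\in W_{13}$. Then the composition of the identifications
$1\to2\to3\to1$, viewed as an automorphism of $W_{13}$, is $T_{\epsilon',u}$.
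\end{lemma}

\begin{proof}
Let $x\in W_{13}$ and $h=\pr{v_2}{x}=\pr{w}{x}$. The first two steps give
\[
x_1=x+\frac{h}{\lambda_{12}}v_1\in W_{12},\qquad
x_2=x_1+\frac{h\lambda_{31}}{\lambda_{12}\lambda_{23}}v_2\in W_{23}.
\]
The last step adds a multiple of $v_3$ and lands in $W_{13}$. Its result is
therefore the $W_{13}$-component of $x_2$, which is
$x+\lambda_{31}(\lambda_{12}\lambda_{23})^{-1}\pr{w}{x}w$.
\end{proof}

\begin{lemma}\label{l:reg}
Regular points are dense in $Y$.
\end{lemma}

\begin{proof}
Let $y\in Y$ have holonomy $\rho$, and suppose that $0\ne X\in\z$. Since $X$
commutes with $A_1$, it is diagonal. Let $U$ be the eigenspace of its largest
eigenvalue, which is positive. Then $U$ is invariant and isotropic, and
$\n=\Sym^2U\subset\g$ is an abelian subalgebra whose elements have square
zero.

The $u_i$ lie in $\ker X$, so the transvections act trivially on $U$. Thus
$\n$ is a $\pi$-module, and $\dim H^1(\pi,\n)\ge\kappa\dim\n>0$. Choose a
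cocycle $c$ with nonzero class. Since $\mathrm{Ad}(A_1)-1$ is invertible on
$\n$, we may assume that $c(a)=0$. Then
\[
\rho_t(\gamma)=(1+tc(\gamma))\rho(\gamma),
\]
with the same vectors $u_i$ and $v^j$, is a path in $Y$.

The two terms of $\rho_t(\gamma)$ have different weights under
$\mathrm{ad}\,X$. For $t\ne0$, a diagonal matrix that commutes with $\rho_t$
therefore commutes with both $\rho$ and $c$. So the new algebra $\z$ is
contained in the old one and does not contain $X$. Repeating this step gives
regular points arbitrarily close to $y$.
\end{proof}

\subsection{Proof of part (ii)}
Let $Y_{\tau,\xi}$ be the set on which the coordinates have signs $\xi$.
Choose a marked point $q_t$ in each triangle $t$, and distinguish one side of
$t$, labelled $13$. To $y\in Y_{\tau,\xi}$ we associate a flat bundle $W$ of
rank $2n-2$.

Over the annulus put $W=v^\perp/\R v$. Over an edge let $W$ be the orthogonal
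complement of the two vectors at its ends. These bundles are identified at
the ends of the edges as above. For a monogon, the two vectors span the same
plane as $v$ and $u_i$. Hence $W$ has trivial holonomy around the monogon and
extends over it. By Lemma~\ref{l:tri}, $W$ extends over each
$t\setminus\{q_t\}$, with holonomy $T_{\epsilon'_t,u_t}$, where $u_t$ is
given by \eqref{eq:v2}. Together with the images of $v^2,\dots,v^n$, this
defines a point $y'\in Y_{n-1}(\epsilon'(\xi),s')$.

We send $y$ to the triple consisting of the absolute values of its
coordinates, the ratio $|m_1/m_2|$, and $y'$. Here $m_2=1$ if $n=1$.

Conversely, let such a triple be given. It determines $m$ and the pairings
along all sides of all faces. Over a triangle take the constant bundle
$\R v_1\oplus\R v_3\oplus W_{13}$, where $\pr{v_1}{v_3}=\lambda_{13}$ and
$W_{13}$ is the fiber of $W$ over the distinguished side. Define $v_2$ by
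\eqref{eq:v2}. By Lemma~\ref{l:tri}, the reduction of this configuration is
identified with $W$ along the whole boundary of the triangle. Over a monogon
take $\R v\oplus\R u_i\oplus W$, with $\pr{u_i}{v}=\mu_i$ and holonomy
$T_{\epsilon_i,u_i}$.

Across each edge there is a unique symplectic gluing that matches the two end
vectors, with the prescribed powers of $m$, and is the identity on $W$. We
obtain a flat bundle $V$ over $\Sh\setminus\{p_1,\dots,p_k\}$.

On each boundary circle of $\Sh$, the line $\R v$ is flat with holonomy $m$
in the direction of $a$, and $v^\perp/\R v=W$. The number $|m|$ exceeds $1$
and the absolute values of all eigenvalues on $W$. So over this circle $V$
splits uniquely as a sum of flat bundles $\R v\oplus W\oplus\R v^*$, with
$\pr{v}{v^*}=1$. There is therefore a unique gluing across the annulus that
matches $v$ and $W$. The splitting also lifts the eigenvectors of $y'$ to
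$v^2,\dots,v^n$.

The two constructions are continuous and inverse to each other. \qed

\subsection{Proof of part (i)}
The space $Y_{n-1}(\epsilon',s')$ is never empty: take a suitable diagonal
$A_1$, all other matrices equal to $1$, and all marked vectors zero. By part
(ii), $Y_\tau\ne\emptyset$. The coordinates of $\tau$ are thus regular
functions on $H'$ that do not vanish identically. By Lemmas~\ref{l:irr}
and~\ref{l:reg}, their product does not vanish identically on any nonempty
open subset of $Y$. \qed

\subsection{Proof of part (iii)}
Choose a Lagrangian subbundle $\Lambda'$ of $W$ over the union of the annulus
and the edges. Orient all edges. Along each edge let $\ell$ be a line in the
plane of the two end vectors, turning in the positive direction from the
first to the second through less than one turn of $\R P^1$. Define
$\Lambda\subset V$ to be $\ell\oplus\Lambda'$ over the edges, and to be the
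preimage of $\Lambda'$ in $v^\perp$ over the annulus. Then $2d(y)-2d(y')$ is
the sum, over all faces, of the differences between the Maslov indices of
$\Lambda$ and $\Lambda'$.

For a triangle, scale the vector $w$ in \eqref{eq:v2} to zero, keeping the
$\lambda_{ij}$ fixed, and carry $\Lambda'$ along continuously. Neither index
changes. At $w=0$ the three vectors lie in one plane, and the difference of
the indices is the number of turns of $\ell$ in that plane. For a monogon
this description holds from the start.

Suppose first that all sides of the face are oriented counterclockwise. A
triangle then contributes $1$ if $\epsilon'_t=-1$ and $2$ if $\epsilon'_t=1$.
For a monogon, the path $\ell$ from $v$ to $T_{\epsilon_i,u_i}^{-1}v$ is
closed up by the straight segment back to $v$. By \eqref{eq:mono}, it
contributes $0$ if $\epsilon_i=1$ and $1$ if $\epsilon_i=-1$.

Each edge is oriented clockwise on exactly one of its two sides, and there
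the contribution is smaller by $1$. The number of edges is
$(3(2\kappa+k)+k)/2$. Hence
\[
2d(y)-2d(y')=\sum_t\frac{3+\epsilon'_t}{2}+\sum_i\frac{1-\epsilon_i}{2}
-\frac{3(2\kappa+k)+k}{2}
=\frac12\sum_t\epsilon'_t-\frac12\sum_i\epsilon_i .
\]
This says that $\sigma(y)=\sigma(y')$. \qed

\section{Proof of Theorem~\ref{t:2}(iv)}\label{s:3}

\subsection{Preparation}

\begin{lemma}\label{l:big}
Let $n\ge1$. Suppose that two marked points, with vectors $u$ and $u'$, are
joined by an embedded arc in the interior of $\Sh$ that misses the other
marked points. Let $x=\pr{u}{u'}$ be computed along this arc. Then $x$ is
unbounded above and below on every nonempty $Y^N$.
\end{lemma}

\begin{proof}
Join the middle of the arc to $\partial\Sh$ by a path, obtaining a tripod.
Choose a triangulation in which a neighborhood of the tripod consists of the
two monogons and a triangle adjacent to both. The third side of this triangle
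is ordinary, because there is more than one triangle.

Let $T,T'$ be the two transvections, and let $v$ be the vector on the short
side between the monogons. The ends of the third side carry $T^{\pm1}v$ and
$T'^{\mp1}v$. Its coordinate is therefore, up to a fixed factor,
\[
\pm\mu^2\pm\mu'^2\pm\mu\mu'x,\qquad \mu=\pr{u}{v},\quad\mu'=\pr{u'}{v}.
\]
By part (i), $Y^N$ contains an admissible point. By part (ii), we can make
this coordinate arbitrarily large while keeping $\mu$, $\mu'$ and $m$ fixed.
So $|x|$ is unbounded. Replacing $u$ by $-u$ preserves $Y^N$ and reverses the
sign of $x$.
\end{proof}

We argue by induction on $n$. For the rest of this section fix $N$ with
$|N|<2n\kappa+k$, and if $n\ge2$ assume part (iv) for $n-1$. The bound is
unchanged by reduction, since
\[
2(n-1)\kappa+(2\kappa+k)=2n\kappa+k .
\]
By parts (ii) and (iii), every set
$Y^N_{\tau,\xi}=Y^N\cap Y_{\tau,\xi}$ is then connected or empty, for every
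$\tau$. For $n=1$ this holds because $Y_0$ is a point.

We fix a particular triangulation $\tau$. Take a one-vertex triangulation of
a closed surface of genus $g-1$, and join a second vertex to the corners of
one triangle. Truncating both vertices gives a triangulation of $\Sh$
without marked points. Replace one edge by $k+1$ parallel copies. Put one
marked point, surrounded by a monogon, in each of the $k$ resulting digons.

No triangle of $\tau$ is glued to itself. The triangle $t_i$ adjacent to the
monogon around $p_i$ has two distinct ordinary edges as its other sides. For
$j\in I$, we say that \emph{$j$ can be reversed at $\xi$} if the following
holds: whenever $Y^N_{\tau,\xi}$ is nonempty, so is the set obtained by
changing the sign $\xi_j$, and the two lie in one component of $Y^N$.

\begin{lemma}\label{l:edge}
An ordinary edge $e$ can be reversed at $\xi$ if $n\ge2$, or if the two
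triangles adjacent to $e$ have opposite signs.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_4$ be the vectors at the corners of the quadrilateral around
$e$, where $e$ is the diagonal $13$. Let $\tau'$ be obtained by flipping $e$
to the diagonal $24$. By part (i), some point of $Y^N_{\tau,\xi}$ lies in a
set $Z=Y^N_{\tau',\xi'}$. The set $Z$ is connected, and all coordinates of
$\tau$ other than $\lambda_e$ have constant signs on it. It suffices to show
that $\lambda_{13}$ takes both signs on $Z$.

Distinguish the side $24$ in the two new triangles $t$ and $t'$. Let
$w_1,w_3$ be the components of $v_1,v_3$ in $W_{24}$. The Pl\"ucker relation
in the plane spanned by $v_2$ and $v_4$ gives
\[
\lambda_{13}\lambda_{24}=\lambda_{12}\lambda_{34}+\lambda_{14}\lambda_{23}
+\lambda_{24}\pr{w_1}{w_3}.
\]
By \eqref{eq:v2}, this becomes
\begin{equation}\label{eq:flip}
\frac{\lambda_{13}\lambda_{24}}
{|\lambda_{12}\lambda_{23}\lambda_{34}\lambda_{14}|^{1/2}}
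=\alpha r+\beta r^{-1}\pm\pr{u_t}{u_{t'}},\qquad
r=\left|\frac{\lambda_{12}\lambda_{34}}{\lambda_{14}\lambda_{23}}
\right|^{1/2}.
\end{equation}
Here $\alpha=\sgn(\lambda_{12}\lambda_{34})$,
$\beta=\sgn(\lambda_{14}\lambda_{23})$, and the remaining sign are constant
on $Z$. The product of the signs of the two triangles of $\tau$ adjacent to
$e$ is $\alpha\beta$.

For fixed $m$, the function $r$ is a monomial in the absolute values of the
coordinates of $\tau'$. It is not constant. Indeed, the sides $12$ and $23$
are distinct edges, so a constant $r$ would force $12=14$ and $34=23$ as
edges. The two triangles would then fill $\Sh$, which is impossible. Hence
$r$ takes all positive values on $Z$ while $m$ and the reduction $y'$ stay
fixed.

If $\alpha\ne\beta$, the right side of \eqref{eq:flip} takes both signs as
$r$ varies. If $\alpha=\beta$ and $n\ge2$, it has the sign $\alpha$ for large
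$r$. On the other hand, $y'$ ranges over a whole level set of $\sigma$ in
$Y_{n-1}$. By Lemma~\ref{l:big}, we can choose $y'$ so that the right side
has the sign $-\alpha$ at $r=1$.
\end{proof}

\begin{lemma}\label{l:point}
For each $i$ there is a sign $\eta_i$, independent of $\xi$, such that the
marked point $p_i$ can be reversed at $\xi$ whenever
$\epsilon'_{t_i}=\eta_i$.
\end{lemma}

\begin{proof}
Let $v$ and $v'$ be the vectors at the two corners of the digon around $p_i$,
with the monogon based at the corner of $v$. Let $b_1,b_2$ be their pairings
along the two sides of the digon. By \eqref{eq:mono}, the sign of $t_i$ is
$\eta_i\sgn(b_1b_2)$ for a fixed sign $\eta_i$. The transports of $v$ along
the two sides differ by the transvection, so
\[
b_2-b_1=\pm\pr{u_i}{v}\pr{u_i}{v'} .
\]
Let $\tau'$ be obtained by basing the monogon at the other corner. Up to
fixed factors, $b_1$, $b_2$ and $\pr{u_i}{v'}$ are three distinct coordinates
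of $\tau'$. By part (i), some point of $Y^N_{\tau,\xi}$ lies in $Y_{\tau'}$.
If $b_1b_2>0$, varying $|b_1|$ in the chart of $\tau'$ makes $\pr{u_i}{v}$
take both signs. The other coordinates of $\tau$ keep their signs.
\end{proof}

\subsection{Proof of part (iv)}
By part (i), every component of $Y^N$ meets some $Y^N_{\tau,\xi}$. So it is
enough to pass between any two nonempty such sets by reversals.

Let $n\ge2$. By Lemma~\ref{l:edge}, every ordinary edge can be reversed.
Reversing an ordinary side of $t_i$ changes the sign of $t_i$. Hence, by
Lemma~\ref{l:point}, every marked point can be reversed too, possibly after
such a preliminary step. All sign vectors are therefore joined.

Let $n=1$. Consider the graph whose vertices are the triangles and whose
edges are the ordinary edges of $\tau$. It is connected and has no loops. By
part (iii), $N=\sum_t\epsilon'_t$. Since $|N|<2\kappa+k$, both signs occur at
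the vertices. By Lemma~\ref{l:edge}, we may interchange opposite signs at the
ends of an edge $e$, and this reverses $\xi_e$. Such moves realize every
rearrangement of the vertex signs.

It remains to join two vectors $\xi$ that give the same vertex signs. They
differ on a set of marked points and on a sum of simple cycles of the graph.
Whether a move is allowed depends only on the vertex signs. So we may
rearrange these signs, perform a sequence of moves that restores the
rearranged signs, and then undo the rearrangement. The net change of $\xi$ is
that of the middle sequence.

To reverse $p_i$, bring the sign $\eta_i$ to $t_i$ and apply
Lemma~\ref{l:point}. To reverse a simple cycle, first arrange that both signs
occur on it. Orient the cycle, and regard the minus signs on it as tokens.
Choose a token followed by a free vertex and advance it one step. Then,
working backwards around the cycle, advance each of the other tokens to the
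former position of the token ahead of it. Finally, advance the first token to
the one original position that is still vacant. Each edge of the cycle has
been crossed exactly once, and the vertex signs are restored. \qed

\section{Proof of Theorem~\ref{t:1}}\label{s:4}

\subsection{Preparation}
In this section $k=0$. The signature argument in the next lemma follows an
idea of Kim and Pansu \cite{KP}. We give a proof because their flexibility
theorem assumes that the genus is large.

\begin{lemma}\label{l:smooth}
Every component of $R$ contains a regular point.
\end{lemma}

\begin{proof}
We use induction on $n$. Let $\rho\in R$ act on $V=\R^{2n}$. If there is a
nonzero invariant isotropic subspace, choose an irreducible one, $U$.
Conjugating by a one-parameter subgroup and passing to the limit, we deform
$\rho$ to $U\oplus(U^\perp/U)\oplus U^*$. If there is no such subspace, every
invariant subspace is symplectic. So three cases remain.

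\emph{Case 1: $V$ is an orthogonal sum of two nonzero invariant subspaces.}
By induction we deform both summands to regular points. By Lemma~\ref{l:irr},
a small further deformation makes them absolutely irreducible and
nonisomorphic. Their sum is then regular.

\emph{Case 2: $V=U\oplus U^*$ with $U$ irreducible.}
Let $D=\R$ if $\End_\pi U=\R$, and otherwise let $D\cong\C$ be a subfield of
$\End_\pi U$. Twist $U$ by a generic character from the identity component of
$\Hom(\pi,D^*)$. Comparing determinants shows that afterwards
$U\not\cong U^*$ and $\End_\pi U=D$.

The module $\n=\Sym^2_DU$ is a direct summand of $\Sym^2_\R U\subset\g$, and
$z\in D$ acts on it by $2z$. Choose a cocycle $c$ with nonzero class in
$H^1(\pi,\n)$, and put $\rho_t=(1+tc)\rho$. Let $t\ne0$, and let $X\in\g$
commute with $\rho_t$. Since $\Hom_\pi(U,V/U)=0$, the element $X$ preserves
$U$ and acts there by some $z\in D$. Commutation gives $2z[c]=0$, so $z=0$.
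Then $X\in\Hom_\pi(U^*,U)=0$. Thus $\rho_t$ is regular.

\emph{Case 3: $V$ is irreducible and $\z\ne0$.}
A nonzero element of $\z$ is skew-adjoint and lies in the division algebra
$\End_\pi V$. Hence a multiple $J$ of it satisfies $J^2=-1$, and $\rho$ takes
values in the centralizer $U(p,q)$ of $J$, where $p+q=n$. Twist $\rho$ by a
generic character with values in $\exp(\R J)$. Then $\End_\pi V=\C$ and
$\z=\R J$.

The image of $dF$ is now $J^\perp$. So near $\rho$ the space $R$ is the zero
set of a single function $\phi$ on a manifold with tangent space
$Z^1(\pi,\g)$. This function has a critical point at $\rho$. By
\cite{Gold84}, its Hessian is a nonzero multiple of the cup product form
\[
c\longmapsto\int_\Sigma\tr(J[c\wedge c]).
\]

Let $\q\subset\g$ consist of the elements that anticommute with $J$. With the
complex structure $X\mapsto JX$ and the trace form, $\q$ is a flat Hermitian
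bundle of signature
\[
(P,Q)=\bigl(\tfrac12n(n+1)-pq,\;pq\bigr),\qquad
P-Q=\tfrac12\bigl((p-q)^2+n\bigr)>0 .
\]
On $H^1(\Sigma,\q)$ the Hessian is a nonzero multiple of the nondegenerate
Hermitian intersection form.

Let $\q_+$ be a maximal positive subbundle of $\q$. The signature of the
intersection form is $\pm4\deg\q_+$ \cite{Ati,Mey}, and the Milnor--Wood
inequality for $U(P,Q)$ gives $|\deg\q_+|\le(g-1)Q$ \cite{DT}. Since
\[
\dim_\C H^1(\Sigma,\q)\ge(2g-2)(P+Q)>4(g-1)Q,
\]
the Hessian is indefinite. It therefore has an isotropic vector outside its
radical. By the implicit function theorem, $\phi$ has zeros arbitrarily close
to $\rho$ at which $d\phi\ne0$. At these points $dF$ is surjective, so they
are regular.
\end{proof}

\begin{lemma}\label{l:lox}
Every component of $R$ contains a point at which $A_1$ is loxodromic.
\end{lemma}

\begin{proof}
For $A\in G$ let $\nu(A)$ be the number of distinct absolute values greater
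than $1$ among its eigenvalues. This function is lower semicontinuous, and
$\nu(A)=n$ exactly when $A$ is loxodromic. Let $C$ be a component of the set
of regular points. Write $(A,B)=(A_1,B_1)$, and let $\nu_A,\nu_B$ be the
maxima of $\nu(A),\nu(B)$ on $C$. We shall prove that
\begin{equation}\label{eq:nu}
\nu_B\ge\min(n,\nu_A+1).
\end{equation}
The same argument applies with $A$ and $B$ interchanged. The two inequalities
force $\nu_A=n$, and Lemma~\ref{l:smooth} then finishes the proof.

The projection $(A,B)\colon H\to G_\C^2$ is surjective, as one sees by taking
$(A_2,B_2)=(B,A)$. By Lemma~\ref{l:irr}, we can therefore choose a point of
$C$ with the following properties. First, $\nu(A)=\nu_A$ and $A$ has distinct
eigenvalues. Second, in any complex symplectic eigenbasis of $A$, every minor
of $B$ is nonzero unless it vanishes identically on $G_\C$.

Group the eigenvalues of $A$ outside the unit circle into real ones and
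conjugate pairs. This gives invariant subspaces $V_1,\dots,V_r$ of dimension
$1$ or $2$, with $r\ge\nu_A$. Let $V_{-j}$ be the dual subspaces, and let
$V_0$ correspond to the eigenvalues on the unit circle. Let $X\in\g$ act by
$j$ on $V_j$.

Each two-dimensional $V_j$ with $j>0$ has a complex structure commuting with
$A$. The space $V_0$ has one that commutes with $A$ and is compatible with the
symplectic form. Let $z\in G$ act on these spaces by rotations
$z_j=e^{i\theta_j}$, trivially on the one-dimensional $V_j$, and dually on the
$V_{-j}$. Replacing $B$ by $Bze^{tX}$ preserves $[A,B]$. It also preserves
$\z$, because the centralizer of $A$ is abelian. So this deformation stays in
$C$.

Order the blocks by decreasing $j$, and let $b=(b_j)\in G$ be the block
diagonal factor in the block $LU$ decomposition of $B$. The entries of the
$b_j$ are ratios of minors of $B$. By our choice of $B$, the complex linear
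and antilinear parts $b_j'$ and $b_j''$ are both nonzero on each space where
we chose a complex structure.

As $t\to\infty$, the eigenvalues of $Bze^{tX}$ fall into groups, and the
$j$th group, divided by $e^{jt}$, converges to the spectrum of $b_jz_j$. To
see this, rescale the columns in $\det(Bze^{tX}-e^{jt}x)$. The limit is
$\det(b_jz_j-x)$ times a nonzero constant and a power of $x$. In particular
$\nu(Bze^{tX})\ge r$ for large $t$. This proves \eqref{eq:nu} if $r=n$. If
$r<n$, we gain one more absolute value in one of two ways.

Suppose that $\dim V_j=2$ for some $j>0$. Choose $z_j$ so that $b'_jz_j$ is a
positive number. The eigenvalues of $b_jz_j$ are then $|b'_j|\pm|b''_j|$, and
their absolute values are distinct.

Suppose that $\dim V_0=2l>0$. Since $b_0$ is symplectic and $b_0''\ne0$, we
have $|\det_\C b_0'|>1$. The trace of $(b_0z_0)^M$ on
$\bigwedge^l(V_0\otimes\C)$ is a trigonometric polynomial in $\theta_0$. Its
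coefficient at $e^{ilM\theta_0}$ is $(\det_\C b'_0)^M$, which is unbounded in
$M$. If the spectrum of $b_0z_0$ lay on the unit circle for all $\theta_0$,
these traces would be uniformly bounded. So for some $\theta_0$ the matrix
$b_0z_0$ has an eigenvalue of absolute value greater than $1$.

In both cases $\nu(Bze^{tX})\ge r+1$ for large $t$, which proves
\eqref{eq:nu}.
\end{proof}

\subsection{Proof of part (i)}
Let $|d|<n(g-1)$. For $j=1,2$, let $U_j(s)\subset R_d$ be the set where
$\rho(a_j)$ is loxodromic of type $s$. Apply Theorem~\ref{t:2}(iv) with
$a=a_j$, $k=0$ and $N=4d$. Every point of $U_j(s)$ is conjugate, under the
connected group $G$, to a point of $Y^N$. Hence $U_j(s)$ is connected or
empty. By Lemma~\ref{l:lox}, every component of $R_d$ meets some $U_1(s)$. It
therefore suffices to find, for each $s$, a representation in $SL(2,\R)^n$
that lies in $U_1(s)\cap U_2(1,\dots,1)$.

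Write $d=d_1+\dots+d_n$ with $|d_i|\le g-1$. We construct representations
$\rho_i\colon\pi\to SL(2,\R)$ with Toledo invariant $d_i$ such that
$\rho_i(a_1)$ and $\rho_i(a_2)$ are hyperbolic with prescribed translation
lengths. If $d_i=0$, take a diagonal representation. Otherwise, collapse all
but the first $|d_i|+1$ handles of $\Sigma$, and take a lift of a suitably
oriented Fuchsian representation of the resulting surface. The two lengths
can be prescribed by Fenchel--Nielsen coordinates.

Choose both lengths strictly decreasing in $i$. Multiplying $\rho_i$ by a
character $\pi\to\{\pm1\}$ does not change $d_i$. In this way we make the
eigenvalues of $\rho_i(a_1)$ have the sign $s_i$, and those of $\rho_i(a_2)$
positive. The sum $\rho_1\oplus\dots\oplus\rho_n$ is the required
representation. \qed

\subsection{Proof of part (ii)}
There are $2n(g-1)-1$ integers $d$ with $|d|<n(g-1)$, and by part (i) each
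contributes one component. For $n\ge3$, each of the two extreme values
contributes $3\cdot2^{2g}$ components \cite{GGM}. \qed

\end{document}
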